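\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}

\title[Squared Dehn twists and monodromy kernels]{Squared Dehn twists, Monodromy Kernels and Deligne's central extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a smooth surface of degree at least $7$ in $\mathbb{CP}^3$, the squared Dehn twists generate a subgroup of infinite index in the symplectic Torelli group. Hence Donaldson's question has a negative answer for these surfaces even up to finite index. The same argument shows that the squares of meridians generate a subgroup of infinite index in the kernel of the monodromy representation of the discriminant complement. There are two ingredients. Graded Floer theory, applied after a generic deformation of the symplectic form, detects a Dehn twist along the Brieskorn sphere $\Sigma(2,3,7)$ modulo squared Dehn twists. The period map of $K3$ surfaces and a theorem of Deligne show that, modulo squared Dehn twists, the square of this element dies in every finite quotient.
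\end{abstract}

\maketitle

\section{Introduction}

A Lagrangian sphere $S$ in a symplectic 4-manifold $(X,\omega)$ determines a Dehn twist $\tau_S\in\pi_0\Symp(X)$, which acts on homology as a reflection. Its square is smoothly isotopic to the identity, but Seidel discovered that it is usually not symplectically so \cite{SeidelGraded,SeidelLectures}. Squared Dehn twists are thus the basic elements of the \emph{symplectic Torelli group}
\[
\cI(X)=\operatorname{Ker}\big(\pi_0\Symp(X)\to\Aut H_2(X;\Z)\big).
\]
They generate a normal subgroup of $\pi_0\Symp(X)$, which we denote by $\cD(X)$. In this paper we prove a general result on the size of $\cI(X)/\cD(X)$ (Theorem \ref{thm:main}). We begin with two applications.

\subsection{Donaldson's question} The following question is due to Donaldson (see \cite{KLMMLefschetz}).

\begin{question}\label{q:donaldson}
Is $\cI(X)=\cD(X)$ for a closed, simply-connected symplectic 4-manifold $X$?
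\end{question}

The answer is positive for a large class of rational surfaces, by Li--Li--Wu \cite{LLW}. Konno--Lin--Mukherjee--Mu\~noz-Ech\'aniz \cite{KLMMLefschetz} showed that it is negative in general, by finding Torelli symplectomorphisms which are smoothly nontrivial. See \cite{spin,YouZhang} for subsequent work. Their obstruction comes from the family Bauer--Furuta invariant and takes values in $\Z/2$. Outside the simply-connected setting, there are also nontrivial Torelli classes on manifolds with no Lagrangian spheres at all \cite{ShSm}. These results leave open the possibility that squared Dehn twists account for the Torelli group of a projective hypersurface up to a finite error. We rule this out.

\begin{theorem}\label{thm:torelli}
Let $X_d\subset\mathbb{CP}^3$ be a smooth surface of degree $d\geq 7$, with the Fubini--Study form. Then $\cD(X_d)$ has infinite index in $\cI(X_d)$. Moreover, the group $\pi_0\Symp(X_d)/\cD(X_d)$ is not residually finite. The same holds for the elliptic surfaces $E(n)$ with $n\geq5$, equipped with a K\"ahler form restricted from the ambient space of a Weierstrass model.
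\end{theorem}

\subsection{Monodromy kernels} The second application is a statement in algebraic geometry. Let $\Phi_d$ be the fundamental group of the space of smooth surfaces of degree $d$ in $\mathbb{CP}^3$. It is generated by \emph{meridians}, i.e., loops which go once around a smooth point of the discriminant. L\"onne \cite{Lonne} found a presentation of $\Phi_d$, and Beauville \cite{Beauville} showed that its image in $\Aut H_2(X_d;\Z)$ is arithmetic. The kernel $K_d$ of this representation is much less understood.

The obvious elements of $K_d$ are the squares of meridians. They generate a normal subgroup $N_d$ of $\Phi_d$. Carlson--Toledo \cite{CT} proved that $K_d$ is large, using representations coming from cyclic covers. However, those representations are nontrivial on $N_d$, so they do not answer the following question.

\begin{question}\label{q:kernel}
Is $K_d/N_d$ finite? In other words, does the Coxeter-type quotient $\Phi_d/N_d$ agree with the arithmetic monodromy group up to a finite kernel?
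\end{question}

Geometrically, $K_d/N_d$ is the fundamental group of the space of homologically marked surfaces of degree $d$ with at most one node.

\begin{theorem}\label{thm:kernel}
For every $d\geq 7$, the group $K_d/N_d$ is infinite.
\end{theorem}

\subsection{The main theorem} Throughout the paper, $f$ denotes one of the two polynomials
\begin{equation}\label{eq:f}
x^6+y^3+z^7,\qquad x^2+y^3+z^{21},
\end{equation}
and $M_f$ denotes its Milnor fiber. Both applications are consequences of the next result.

\begin{theorem}\label{thm:main}
Let $X$ be a closed, simply-connected symplectic 4-manifold such that $c_1(X)$ is divisible by an integer $N\geq3$. Suppose that $M_f$ is symplectically embedded in $X$. Let $G\subset\pi_0\Symp(X)$ be any subgroup containing the Dehn twists along the vanishing cycles of $M_f$. Then:
\begin{enumerate}
\item The group $\overline G=G/(G\cap\cD(X))$ is not residually finite.
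\item The group $Q=(G\cap\cI(X))/(G\cap\cD(X))$ cannot be both finitely generated and residually finite. In particular, it is infinite.
\end{enumerate}
\end{theorem}

Here is an outline of the proof. The manifold $M_f$ contains three disjoint copies $M_1,M_2,M_3$ of the Milnor fiber of $x^2+y^3+z^7$, and their boundary Dehn twists $\zeta_1,\zeta_2,\zeta_3$ are conjugate in $G$. A product of squared Dehn twists involves only finitely many homology classes, whereas each $M_i$ contains Lagrangian spheres in infinitely many classes. So we can deform $\omega$ until the given product becomes Hamiltonian, while one sphere in each $M_i$ stays Lagrangian. Comparing the gradings of these spheres shows that $\zeta_1^2\neq\zeta_2^2$ in $\overline G$. On the other hand, Deligne's theorem implies that $\zeta_1^2$ dies under every homomorphism from the local monodromy subgroup of $\overline G$ to a residually finite group. If $Q$ were finite, we could apply this to the conjugation action on certain virtually abelian subgroups of $\overline G$. This would force $\zeta_1^2=\zeta_2^2$.

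The gradings, the boundary twists and the fragility of $\tau_S^2$ under deformation are all due to Seidel \cite{SeidelGraded,SeidelLectures}. The idea of removing spherical objects by a generic deformation appears in work of Huybrechts--Macr\`i--Stellari \cite{HMS}. Non-residually finite central extensions were applied to K\"ahler groups by Toledo \cite{Toledo} and to high-dimensional mapping class groups by Krannich--Randal-Williams \cite{KRW}.

\begin{remark}
Our method does not cover $d=5,6$, where the divisibility of $c_1$ is $1$ and $2$. It does not produce an element of infinite order in $Q$, and it does not decide whether the classes it detects are smoothly trivial.
\end{remark}

\textbf{Organization of the paper:} Section \ref{sec:milnor} collects the facts we need about Milnor fibers and their lattices. In Section \ref{sec:proof} we deduce all three theorems from Propositions \ref{prop:grading} and \ref{prop:residual}. The first proposition is proved in Section \ref{sec:floer} by symplectic methods. The second is proved in Section \ref{sec:period} using the period map.

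\section{Milnor Fibers and Their Monodromy}\label{sec:milnor}

\subsection{Three conjugate boundary twists}
We recall some standard facts; see \cite{Keating,SeidelGraded,SeidelLectures}. Let $h$ be a polynomial on $\C^3$ with an isolated singularity at the origin. Its Milnor fiber $M_h$ is a simply-connected Liouville domain, well defined up to Liouville deformation. When we speak of a symplectic embedding of $M_h$, any representative is allowed. This is harmless, since any representative embeds in any other after rescaling.

Let $\Pi_h$ be the fundamental group of the discriminant complement in the base of the miniversal deformation. It is generated by meridians, which are all conjugate. Symplectic parallel transport gives a homomorphism
\[
\Pi_h\to\pi_0\Symp(M_h,\partial M_h)
\]
which sends meridians to the Dehn twists along vanishing cycles. If a fiber of the deformation has singular points $h_1,\dots,h_r$, then there are disjoint symplectic embeddings $M_{h_i}\hookrightarrow M_h$ and homomorphisms $\Pi_{h_i}\to\Pi_h$ which are compatible with parallel transport.

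We now set
\[
g=x^2+y^3+z^7.
\]
The boundary of $M_g$ is the homology sphere $\Sigma(2,3,7)$. Let $\psi\in\Pi_g$ be the class of the loop of surfaces $\{g=te^{i\theta}\}$, $0\le\theta\le2\pi$, and let
\[
\zeta=\psi^{42}.
\]

\begin{lemma}\label{lem:three}
There are three disjoint symplectically embedded copies $M_1,M_2,M_3\subset M_f$ of $M_g$ such that the corresponding images $\zeta_1,\zeta_2,\zeta_3\in\Pi_f$ of $\zeta$ are conjugate.
\end{lemma}

\begin{proof}
Suppose $f=x^6+y^3+z^7$. For a monic polynomial $P$ of degree $6$, the surface $P(x)+y^3+z^7=0$ is smooth exactly when $P$ has distinct roots. This gives a homomorphism from the braid group $B_6$ to $\Pi_f$. If $P$ has three distinct double roots $x_1,x_2,x_3$, the surface has three singular points isomorphic to that of $g$. These define $M_1,M_2,M_3$.

Now replace each factor $(x-x_i)^2$ by $(x-x_i)^2-t_i$, with $t_i\neq0$ small. Near $x_i$, the other factors of $P$ form a unit, which can be absorbed by rescaling $y$ and $z$. So the $i$-th image of $\psi$ is obtained by rotating $t_i$ once. This is the half twist on the $i$-th pair of roots, and these three half twists are conjugate in $B_6$.

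For $f=x^2+y^3+z^{21}$, we use the surfaces $x^2+y^3+P(z)=0$ with $P=\prod_i((z-z_i)^7-t_i)$. The $i$-th image of $\psi$ rotates the $i$-th cluster of seven roots by $2\pi/7$. These three braids are conjugate in $B_{21}$.
\end{proof}

\subsection{The Milnor lattice}
Let $\Lambda=H_2(M_f;\Z)$, an even lattice. For $x^p+y^q+z^r$, the eigenvalues of the classical monodromy are $\exp(2\pi i(a/p+b/q+c/r))$ with $0<a<p$, $0<b<q$, $0<c<r$. For the polynomials (\ref{eq:f}) none of these equals $1$, so $\Lambda$ is nondegenerate. It contains the mutually orthogonal unimodular sublattices
\[
\Lambda_i=H_2(M_i;\Z)\cong U\oplus U\oplus(-E_8),
\]
where $U$ is the hyperbolic plane. Let $\Gamma\subset O(\Lambda)$ be the image of $\Pi_f$, and let $\Gamma_1\subset\Gamma$ be the image of the copy of $\Pi_g$ belonging to $M_1$. The group $\Gamma_1$ preserves $\Lambda_1$ and fixes $\Lambda_1^\perp$ pointwise.

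For an isotropic vector $u$ and a vector $v\in u^\perp$, the \emph{Eichler transformation} $E(u,v)$ is defined by
\[
E(u,v)a=a+(a\cdot u)v-(a\cdot v)u-\tfrac12(v\cdot v)(a\cdot u)u .
\]
It is additive in $v$, and $\gamma E(u,v)\gamma^{-1}=E(\gamma u,\gamma v)$ for every isometry $\gamma$. If $v$ is also isotropic, then $E(u,v)=E(v,u)^{-1}$. We need two known results.

\begin{itemize}
\item (Ebeling \cite{Ebeling}.) For an isolated surface singularity in $\C^3$ which is not of hyperbolic type $T_{p,q,r}$, the monodromy group consists of all isometries of the Milnor lattice which act trivially on the discriminant group and preserve the orientation of maximal positive subspaces. In particular, the monodromy groups of $f$ and $g$ contain all Eichler transformations of their lattices.
\item (Eichler's criterion \cite[Proposition 3.3]{GHS}.) Suppose that an even lattice $\Lambda$ contains $U\oplus U$, and let $e,e'$ be the standard basis of the first summand. The group generated by the $E(e,v)$ and $E(e',v)$ with $v\perp e,e'$ acts transitively on the vectors $r$ of a given square with $r\cdot\Lambda=\Z$.
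\end{itemize}

For a nonzero isotropic vector $u\in\Lambda_1^\perp$, we set
\[
A_u=\{E(u,v)\mid v\in\Lambda_1\}\subset\Gamma.
\]
This group is isomorphic to $\Z^{12}$ and is normalized by $\Gamma_1$.

\begin{lemma}\label{lem:generate}
The group $\Gamma$ is generated by $\Gamma_1$ and the subgroups $A_u$.
\end{lemma}

\begin{proof}
Let $H$ be the subgroup they generate, and let $e,e'$ be the standard basis of the first hyperbolic plane in $\Lambda_1$. We claim that $E(e,v)\in H$ for every $v\perp e,e'$. For $v\in\Lambda_1$, this element lies in $\Gamma_1$. For an isotropic $u\in\Lambda_1^\perp$, we have $E(e,u)=E(u,e)^{-1}\in A_u$. So it is enough to see that $\Lambda_1^\perp$ is spanned by isotropic vectors. This holds because it contains a hyperbolic pair $e_2,e_2'\in\Lambda_2$, and $a+e_2-\frac12(a\cdot a)e_2'$ is isotropic for every $a\perp e_2,e_2'$. The same argument shows that $E(e',v)\in H$.

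The vanishing cycles of $f$ form a single $\Gamma$-orbit up to sign, and some of them lie in the unimodular lattice $\Lambda_1$. Hence every vanishing cycle $r$ satisfies $r\cdot r=-2$ and $r\cdot\Lambda=\Z$. By Eichler's criterion, the reflection in $r$ is conjugate under $H$ to a reflection in $\Gamma_1$. These reflections generate $\Gamma$, so $H=\Gamma$.
\end{proof}

\section{The Torelli Group Modulo Squared Dehn Twists}\label{sec:proof}

\subsection{Proof of the main theorem}
Let $X$ and $N$ be as in Theorem \ref{thm:main}. Extending by the identity gives a homomorphism $\Pi_f\to G$. We keep the notation $\zeta_i$ for the images of these elements. The proof rests on the following two propositions.

\begin{proposition}\label{prop:grading}
If $\zeta_1^{k_1}\zeta_2^{k_2}\zeta_3^{k_3}\in\cD(X)$, then $k_1\equiv k_2\equiv k_3 \pmod N$.
\end{proposition}

\begin{proposition}\label{prop:residual}
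Let $W$ be the quotient of $\Pi_g$ by the squares of the meridians. Then $\zeta$ is central in $W$, and $\zeta^2$ lies in the kernel of every homomorphism from $W$ to a residually finite group.
\end{proposition}

We also use two classical facts about a finitely generated, residually finite group $R$. The group $\Aut(R)$ is residually finite \cite{Baumslag}, and so is every semidirect product $R\rtimes\Z$ \cite{Malcev}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Squares of meridians map to squared Dehn twists. Hence the embedding of $M_1$ induces a homomorphism $j\colon W\to\overline G$. Let $\xi=j(\zeta^2)$, the class of $\zeta_1^2$.

(1) By Proposition \ref{prop:residual}, the element $\xi$ dies in every finite quotient of $\overline G$. Since $N\geq3$, Proposition \ref{prop:grading} with $(k_1,k_2,k_3)=(2,0,0)$ shows that $\xi\neq1$.

(2) Let $\rho\colon\overline G\to\Aut H_2(X;\Z)$ be the action on homology, so that $Q=\operatorname{Ker}\rho$. As $\Lambda$ is nondegenerate, we have
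\[
H_2(X;\Q)=(\Lambda\otimes\Q)\oplus(\Lambda\otimes\Q)^\perp,
\]
and $\Pi_f$ acts trivially on the second summand. We may therefore regard $\Gamma$ as a subgroup of the image of $\rho$.

Suppose that $Q$ is finitely generated and residually finite. For a nonzero isotropic $u\in\Lambda_1^\perp$, consider the extension
\[
1\to Q\to \widetilde A_u:=\rho^{-1}(A_u)\to A_u\cong\Z^{12}\to 1 .
\]
Every extension with quotient $\Z$ splits, so $\widetilde A_u$ is obtained from $Q$ by twelve successive semidirect products with $\Z$. It is therefore finitely generated and residually finite, and $\Aut(\widetilde A_u)$ is residually finite.

Since $\rho(j(W))=\Gamma_1$ normalizes $A_u$, conjugation defines a homomorphism $W\to\Aut(\widetilde A_u)$. It kills $\zeta^2$ by Proposition \ref{prop:residual}. In other words, $\xi$ commutes with every element of $\widetilde A_u$.

Let $Z$ be the centralizer of $\xi$ in $\overline G$. We have shown that $Z$ contains every $\widetilde A_u$. In particular it contains $Q$, so $Z=\rho^{-1}(\rho(Z))$. It also contains $j(W)$, because $\zeta$ is central in $W$. By Lemma \ref{lem:generate}, $\rho(Z)$ contains $\Gamma$. Hence $Z$ contains the whole image of $\Pi_f$.

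By Lemma \ref{lem:three}, an element of this image conjugates $\zeta_1$ to $\zeta_2$. It follows that $\zeta_1^2=\zeta_2^2$ in $\overline G$. Applying Proposition \ref{prop:grading} with $(k_1,k_2,k_3)=(2,-2,0)$, we find that $N$ divides $2$. This is a contradiction.
\end{proof}

\subsection{Hypersurfaces and elliptic surfaces}

\begin{proof}[Proof of Theorems \ref{thm:torelli} and \ref{thm:kernel}]
Let $d\geq7$ and consider the projective closure of the surface
\[
F=x^6+y^3+z^7+ax^d+by^d+cz^d=0 .
\]
The linear system spanned by these monomials has the origin as its only base point. By Bertini's theorem, for generic $a,b,c$ the origin is the only singular point. Changing each coordinate separately identifies the germ of $F$ there with $f=x^6+y^3+z^7$. So a nearby smooth surface $X_d$ contains $M_f$ symplectically. By Moser's theorem, all smooth surfaces of degree $d$ are symplectomorphic. They are simply connected, and $c_1$ is divisible by $N=d-4\geq3$. Theorem \ref{thm:main} with $G=\pi_0\Symp(X_d)$ now gives Theorem \ref{thm:torelli} for $X_d$.

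For $E(n)$, the class $c_1$ is divisible by $n-2\geq3$. The Weierstrass surface $x^2+y^3+z^{21}+z^{6n}=0$ has a singular point of type $x^2+y^3+z^{21}$, and adding a small constant smooths it to $E(n)$. So the same argument applies.

Finally, let $G$ be the image of the symplectic monodromy $\Phi_d\to\pi_0\Symp(X_d)$. The singularity of $F$ can be Morsified by adding small affine linear functions, which preserves the degree and creates no singular points away from the origin. Hence $G$ contains the Dehn twists along the vanishing cycles of $M_f$. The subgroup $K_d$ maps onto $G\cap\cI(X_d)$, and $N_d$ maps into $\cD(X_d)$. So $K_d/N_d$ surjects onto $Q$, which is infinite by Theorem \ref{thm:main}.
\end{proof}

\section{Gradings and Deformations of the Symplectic Form}\label{sec:floer}

In this section we prove Proposition \ref{prop:grading}.

\subsection{Graded symplectomorphisms}
We follow \cite{SeidelGraded}. Since $c_1(X)$ is divisible by $N$, the bundle of Lagrangian Grassmannians of $X$ has a $\Z/2N$-covering which restricts to the standard connected covering on each fiber. It is unique up to isomorphism, as $X$ is simply connected. A \emph{grading} of a Lagrangian submanifold is a lift of its tangent planes to this covering. Every Lagrangian sphere admits gradings.

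Every symplectomorphism $\phi$ has $2N$ lifts $\widetilde\phi$ to the covering, and they differ by deck transformations. Over a connected open set on which $\phi$ is the identity, $\widetilde\phi$ acts by an element of $\Z/2N$. We call this element its \emph{shift} on that set.

\begin{lemma}[Seidel {\cite[Section 4c]{SeidelGraded}}]\label{lem:shift}
The class $\zeta_i$ is represented by a symplectomorphism supported in a collar of $\partial M_i$. The lift which has shift $0$ outside $M_i$ has shift $2\epsilon$ on the part of $M_i$ inside the collar. Here $\epsilon=\pm1$ depends only on conventions.
\end{lemma}

Indeed, for a polynomial of weights $\beta_j$ and degree $\beta$, Seidel shows that the $\beta$-th power of the monodromy is the boundary twist of the circle action, and that its shift is $\pm2(\beta-\sum\beta_j)$. In our case $\beta-\sum\beta_j=42-(21+14+6)=1$.

The next lemma uses the following results of Fukaya--Oh--Ohta--Ono \cite{FOOO}. Let $L$ be a closed, relatively spin Lagrangian submanifold of a closed symplectic manifold, and suppose that the rational homology of $L$ injects into that of the ambient manifold.
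\begin{itemize}
\item After a bulk deformation, $L$ admits a bounding cochain.
\item For two bounding cochains on $L$ with the same bulk deformation, Floer cohomology over the Novikov field $\mathbb K$ is the cohomology of a differential on $H^*(L;\mathbb K)$.
\item Floer cohomology over $\mathbb K$ is unchanged when one of the two entries, together with its bounding cochain, is moved by a Hamiltonian isotopy.
\end{itemize}
For graded Lagrangians, these complexes and isomorphisms are $\Z/2N$-graded.

\begin{lemma}\label{lem:floer}
Let $\omega'$ be a symplectic form on $X$ whose first Chern class is divisible by $N\geq3$, and let $L$ be an $\omega'$-Lagrangian sphere. Let $\phi_t$ be a Hamiltonian isotopy starting at the identity, such that $\phi_1$ is the identity near $L$. Then the lift $\widetilde\phi_1$ determined by the isotopy has shift $0$ near $L$.
\end{lemma}

\begin{proof}
Since $L\cdot L=-2$, the above results apply. Fix a grading $\widetilde L$, and let $m$ be the shift, so that $\widetilde\phi_1(\widetilde L)=\widetilde L[m]$. A differential of odd degree on $H^*(S^2;\mathbb K)$ vanishes. Hence
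\[
H^*(S^2;\mathbb K)\cong HF^*(\widetilde L,\widetilde L)\cong HF^*(\widetilde L,\widetilde L[m])\cong H^{*+m}(S^2;\mathbb K)
\]
as $\Z/2N$-graded vector spaces. So the subset $\{0,2\}\subset\Z/2N$ is invariant under translation by $m$. As $2N>4$, this forces $m=0$.
\end{proof}

\subsection{Fragile symplectomorphisms}
The following is a version of a notion from \cite{SeidelLectures} in which the direction of the deformation is fixed.

\begin{definition}
Let $\eta$ be a closed 2-form on $X$ and put $\omega_s=\omega+s\eta$. We call $\phi\in\Symp(X,\omega)$ \emph{$\eta$-fragile} if there is a smooth family $\phi_s\in\Symp(X,\omega_s)$, defined for small $s\geq0$, such that $\phi_0=\phi$ and $\phi_s$ is Hamiltonian for $s>0$.
\end{definition}

\begin{lemma}\label{lem:fragile}
Let $S_1,\dots,S_r$ be Lagrangian spheres in $(X,\omega)$, and let $\phi$ be a symplectomorphism in the class $\tau_{S_1}^{\pm2}\cdots\tau_{S_r}^{\pm2}$. Let $\eta$ be a closed 2-form with $\phi^*\eta=\eta$ and $\int_{S_j}\eta\neq0$ for all $j$. Then $\phi$ is Hamiltonian with respect to $\omega_s$ for all small $s>0$.
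\end{lemma}

\begin{proof}
Since $X$ is simply connected, symplectic isotopies are Hamiltonian. The $\eta$-fragile maps form a group. This group contains the Hamiltonian diffeomorphisms of $\omega$, because we may use the same Hamiltonian function for every $s$. It depends only on the cohomology class of $\eta$. Indeed, if $\eta'$ is cohomologous to $\eta$, Moser's argument gives a smooth family of diffeomorphisms $m_s$ with $m_0=\mathrm{id}$ and $m_s^*(\omega+s\eta)=\omega+s\eta'$, and we conjugate by $m_s$.

Fix $j$. After changing $\eta$ by an exact form, we may assume that on a Weinstein neighborhood of $S_j$ it is a nonzero multiple of the pullback of the area form of $S^2$. Seidel \cite[Proposition 1.1]{SeidelLectures} proved that for this deformation of $T^*S^2$, the square of the model Dehn twist extends to a smooth family of symplectomorphisms which are symplectically isotopic to the identity for $s\neq0$. For small $s$, these maps and isotopies are supported in the given neighborhood. So each $\tau_{S_j}^2$ is $\eta$-fragile, and hence so is $\phi$.

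Let $\phi_s$ be a family as in the definition. By assumption, $\phi$ itself preserves $\omega_s$. So $\phi^{-1}\phi_s$ is an $\omega_s$-symplectomorphism which tends to the identity in $C^\infty$ as $s\to0$. A Weinstein neighborhood of the diagonal can be chosen to depend smoothly on $s$. For small $s$, the graph of $\phi^{-1}\phi_s$ is then the graph of a small closed 1-form, and scaling this form gives a symplectic isotopy to the identity. Thus $\phi$ is Hamiltonian for $\omega_s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:grading}]
Represent each $\zeta_i$ as in Lemma \ref{lem:shift}, with support in a collar $C_i$ of $\partial M_i$, and let $\phi=\zeta_1^{k_1}\zeta_2^{k_2}\zeta_3^{k_3}$. By assumption, $\phi$ lies in a class $\tau_{S_1}^{\pm2}\cdots\tau_{S_r}^{\pm2}$.

The vanishing cycles of $M_i$ span $\Lambda_i$ and are permuted by an infinite group of isometries. So they represent infinitely many homology classes. Choose one of them, $L_i$, with $[L_i]\neq\pm[S_j]$ for all $j$. Using the Liouville flow, we may assume that $L_i$ is disjoint from $C_i$.

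No $[S_j]$ lies in the real span of the three classes $[L_i]$. For if $[S_j]=\sum a_i[L_i]$, then the numbers $2a_i=-S_j\cdot L_i$ are integers with $\sum_{i=1}^3(2a_i)^2=4$. This forces $[S_j]=\pm[L_i]$ for some $i$, which we have excluded.

Hence there is a class in $H^2(X;\R)$ which vanishes on every $L_i$ and on no $S_j$. The sets $L_i$ and $C_i$ are mutually disjoint, and $H^2(C_i;\R)=0$. So we can represent this class by a closed form $\eta$ which vanishes near all of them. Then $\phi^*\eta=\eta$, and each $L_i$ is Lagrangian for $\omega_s$. By Lemma \ref{lem:fragile}, $\phi$ is Hamiltonian for $\omega_s$ when $s>0$ is small.

The covering of the Lagrangian Grassmannian bundle and the lifts of $\phi$ extend continuously along the family $\omega_s$, so the shifts do not depend on $s$. By Lemma \ref{lem:shift}, the lift determined by the Hamiltonian isotopy has shift $c+2\epsilon k_i$ near $L_i$, for some constant $c\in\Z/2N$. All three shifts vanish by Lemma \ref{lem:floer}. Therefore $2k_1\equiv2k_2\equiv2k_3\pmod{2N}$.
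\end{proof}

\section{The Period Map and Deligne's Extension}\label{sec:period}

It remains to prove Proposition \ref{prop:residual}. We write $\Lambda_g=U\oplus U\oplus(-E_8)$ for the Milnor lattice of $g$. By Ebeling's theorem, the monodromy group $\Gamma_g$ is the group of all isometries of $\Lambda_g$ which preserve the orientation of positive 2-planes.

\subsection{The period map}
Let $B\cong\C^{11}$ be the space of surfaces
\[
x^2+y^3+z^7+y\sum_{i=0}^4a_iz^i+\sum_{i=0}^5b_iz^i=0 .
\]
Let $B'\subset B$ be the locus where the surface has at most rational double points, and let $B^\circ\subset B'$ be the locus where it is smooth. The action
\[
\lambda\cdot(x,y,z)=(\lambda^{21}x,\lambda^{14}y,\lambda^6z)
\]
of $\C^*$ induces an action on $B$ with positive weights. So $B^\circ$ is homotopy equivalent to its germ at the origin, and we obtain a homomorphism $\pi_1(B^\circ)\to\Pi_g$. It sends meridians to meridians. It is surjective because $B$ contains the level sets of a Morsification of $g$. The orbit of the surface $\{g=t\}$ under the unit circle is the loop $\{g=\lambda^{42}t\}$, which represents $\zeta$.

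Let $\Omega$ be one of the two components of
\[
\{w\in\Lambda_g\otimes\C\mid w\cdot w=0,\ w\cdot\overline w>0\}.
\]
It is a $\C^*$-bundle over a bounded symmetric domain. Hence $\pi_1(\Omega)\cong\Z$, generated by the loop $e^{i\theta}w$. Let $\Omega^\circ\subset\Omega$ be the complement of the locally finite family of hyperplane sections $r^\perp$, where $r\in\Lambda_g$ and $r\cdot r=-2$.

\begin{theorem}[Brieskorn \cite{Brieskorn}, Looijenga \cite{Looijenga}]\label{thm:period}
The periods of the residue of $dx\wedge dy\wedge dz$ define an isomorphism $B'\cong\Omega/\Gamma_g$. It identifies $B^\circ$ with $\Omega^\circ/\Gamma_g$, and $\Gamma_g$ acts freely on $\Omega^\circ$.
\end{theorem}

The surfaces in $B'$ are the affine Weierstrass models of elliptic $K3$ surfaces with a fiber of type $\mathrm{II}^*$ at $z=\infty$. The theorem is a form of the Torelli theorem and of the surjectivity of the period map for these surfaces.

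Let $\widetilde\Gamma_g$ be the group of all lifts of elements of $\Gamma_g$ to the universal cover $\widetilde\Omega$. Since $\Gamma_g$ commutes with scalar multiplication, we have a central extension
\[
1\to\pi_1(\Omega)\to\widetilde\Gamma_g\to\Gamma_g\to1 .
\]

\begin{lemma}\label{lem:W}
There is a surjection $\widetilde\Gamma_g\to W$ which sends a generator of $\pi_1(\Omega)$ to $\zeta$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:period}, $\pi_1(B^\circ)$ is an extension of $\Gamma_g$ with kernel $\pi_1(\Omega^\circ)$. The inclusion $\Omega^\circ\subset\Omega$ induces a surjection $\pi_1(B^\circ)\to\widetilde\Gamma_g$. Its kernel is generated by small loops around generic points of the divisors $r^\perp$. At such a point, $\Omega\to B'$ is locally the quotient by the reflection in $r$, so these loops are squares of meridians. Thus the surjection $\pi_1(B^\circ)\to W$ factors through $\widetilde\Gamma_g$.

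The $\C^*$-action scales the residue form by $\lambda^{21+14+6-42}=\lambda^{-1}$. So the circle orbit which represents $\zeta$ lifts to the closed loop $\lambda^{-1}w$, $|\lambda|=1$. This loop generates $\pi_1(\Omega)$.
\end{proof}

\subsection{Deligne's theorem}
Let $\widetilde\Sp_4(\Z)$ be the preimage of $\Sp_4(\Z)$ in the universal cover of $\Sp_4(\R)$, and let $\kappa$ be a generator of its central subgroup $\pi_1(\Sp_4(\R))\cong\Z$.

\begin{theorem}[Deligne \cite{Deligne}]\label{thm:deligne}
Every subgroup of finite index in $\widetilde\Sp_4(\Z)$ contains $\kappa^2$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:residual}]
The element $\zeta$ is central by Lemma \ref{lem:W}. By the same lemma and Theorem \ref{thm:deligne}, it suffices to construct a homomorphism $\widetilde\Sp_4(\Z)\to\widetilde\Gamma_g$ which sends $\kappa$ to a generator of $\pi_1(\Omega)$.

Give $\bigwedge^2\Z^4$ the wedge pairing, oriented so that the invariant symplectic bivector $\theta$ has square $2$. Then $\Sp_4(\Z)$ acts on
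\[
V=\theta^\perp\cong U\oplus U\oplus\langle-2\rangle .
\]
A root of $E_8$ gives a primitive embedding $V\subset\Lambda_g$. The discriminant group of $V$ has order $2$, so every isometry of $V$ extends to $\Lambda_g$ by the identity on $V^\perp$. In the same way, $\Sp_4(\R)$ acts on $\Lambda_g\otimes\R$. Being connected, it preserves $\Omega$, and its universal cover acts on $\widetilde\Omega$. This defines the homomorphism.

Choose a complex structure on $\R^4$ compatible with $\theta$, and let $T\subset\C^4$ be its $i$-eigenspace. The line $\bigwedge^2T$ lies in $V\otimes\C$, and it is spanned by a vector $w$ with $w\cdot w=0$ and $w\cdot\overline w>0$. Replacing $w$ by $\overline w$ if necessary, we have $w\in\Omega$. The subgroup $\mathrm U(2)\subset\Sp_4(\R)$ acts on $w$ by the determinant or its inverse. Both the inclusion of $\mathrm U(2)$ in $\Sp_4(\R)$ and the determinant induce isomorphisms on $\pi_1$. Hence $\kappa$ maps to a generator of $\pi_1(\Omega)$.
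\end{proof}

\end{document}
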